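\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rems}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[$L^2$ Hodge theory of singular spaces]
{The Cheeger--Goresky--MacPherson conjecture and the Hodge--Riemann relations for singular K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $L^2$-cohomology of a compact Hermitian complex space with arbitrary singularities is its intersection cohomology, as Cheeger, Goresky and MacPherson conjectured for projective varieties. We also obtain the $L^2$ Stokes formula in every degree and, for K\"ahler spaces, the Hodge decomposition, the hard Lefschetz theorem and the mixed Hodge--Riemann relations for $L^2$ forms. The coefficients may be any polarized variation of Hodge structure.
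\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

In the 1970s two theories were found which restore Poincar\'e duality on a singular space. That of Cheeger \cite{ch} uses square integrable forms on the regular part. That of Goresky and MacPherson, intersection cohomology, is topological (see \cite{gm}). Cheeger showed that the two are isomorphic for a class of spaces with metrically conical singularities.

The value of an analytic description can be seen on a compact K\"ahler manifold, where $L^2$ methods turn pointwise linear algebra into theorems on cohomology. They give the Hodge decomposition, the hard Lefschetz theorem and the Hodge--Riemann relations. By the work of Dinh and Nguy\^en \cite{dn}, they also give the mixed versions, in which one K\"ahler form is replaced by several. On a singular projective variety the Fubini--Study metric is incomplete and usually far from conical, and these methods break down. Our aim is to make them work there.

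Let $Y$ be a reduced complex space of pure dimension $n$. A {\it Hermitian metric} on $Y$ is a metric on the regular part which, near each point of $Y$, is induced by a smooth Hermitian metric through a local embedding in $\C^N$. Any two such metrics are locally equivalent on $Y$. The metric is {\it K\"ahler} if its fundamental form $\omega$ is closed. Let $U$ be a dense open subset of the regular part such that $Y\setminus U$ is analytic.

A {\it polarized complex variation of Hodge structure} on $U$ is a Hermitian vector bundle $(V,h)$ with an orthogonal decomposition $V=\bigoplus V^\ell$ and a flat connection
$$D=\partial+\overline\partial+\theta+\overline\theta .$$
Here $\partial+\overline\partial$ is a metric connection preserving each $V^\ell$, the $(1,0)$-form $\theta$ sends $V^\ell$ to $V^{\ell-1}$, and $\overline\theta$ is its $h$-adjoint. The Hermitian form $\sum(-1)^\ell h|_{V^\ell}$ is flat. Combined with the wedge product, it associates a scalar form $\{u,v\}$ to two $V$-valued forms. We say that a form of bidegree $(i,j)$ with values in $V^\ell$ has {\it level} $i+\ell$. The main example is $V=V^0=\C$, $D=d$. In that case $\{u,v\}=u\wedge\overline v$, and the $k$-forms of level $p$ are the $(p,k-p)$-forms.

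For an open set $O\subset Y$, let $\cL^k(O)$ be the space of $V$-valued $k$-forms $u$ on $O\cap U$ such that $u$ and $Du$ are square integrable near every point of $O$. Derivatives are always taken in the sense of distributions on $U$, so no boundary condition is imposed along $Y\setminus U$. Supports are taken in $Y$, and a subscript $c$ indicates compact support. We obtain a complex $\cL^\bullet$ of fine sheaves on $Y$. For compact $Y$, the cohomology of $\cL^\bullet(Y)$ is the {\it $L^2$-cohomology} $H^\bullet_{(2)}(U,V)$. It does not change if one uses only smooth forms \cite{ch}. We write $\IC(V)$ for the intersection complex of middle perversity, normalized so that on $U$ it is the sheaf of flat sections in degree $0$. Its hypercohomology is $IH^\bullet(Y,V)$.

\smallskip

In 1982 Cheeger, Goresky and MacPherson \cite{cgm} conjectured a positive answer to the following question.

\smallskip

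{\it Is the $L^2$-cohomology of a projective variety, for the Fubini--Study metric, equal to its intersection cohomology? Do its harmonic forms have the same properties as on a compact K\"ahler manifold?}

\smallskip

Normal surfaces were treated by Hsiang and Pati \cite{hp} and by Nagase \cite{na}. In higher dimension the main results concern isolated singularities, with $V=\C$ and $U$ the regular part.

\begin{theorem}[Ohsawa \cite{oh1,oh3}]
If $Y$ is projective with isolated singularities, then $H^k_{(2)}(U)\simeq IH^k(Y)$ for all $k$.
\end{theorem}

\begin{theorem}[Pardon--Stern \cite{ps}, Grieser--Lesch \cite{gl}]
Under the same hypothesis, $H^k_{(2)}(U)$ has a pure Hodge structure, and the Stokes formula \eqref{stokes} below holds for $k\neq n-1,n$.
\end{theorem}

Non-isolated singularities were considered in \cite{oh2}, but as far as we know the conjecture has remained open for them. More is known for specially chosen complete metrics. See Zucker \cite{zu}, Cattani--Kaplan--Schmid \cite{cks} and Kashiwara--Kawai \cite{kk} for the complement of a normal crossing divisor, Saper \cite{sap} for isolated singularities, and Shentu--Zhao \cite{sz} for general spaces. The Hodge theory of intersection cohomology itself has been developed by other means \cite{sa,dcm,moc}. We use none of these results.

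Here are our main theorems. In all three, $V$ is any polarized complex variation of Hodge structure on $U$, and the singularities of $Y$ are arbitrary.

\begin{thmA}
The complex $\cL^\bullet$ is canonically isomorphic to $\IC(V)$ in the derived category. In particular, if $Y$ is compact, then for every Hermitian metric and every $k$,
$$H^k_{(2)}(U,V)\simeq IH^k(Y,V).$$
\end{thmA}

A form $u\in L^2$ is called {\it harmonic} if $Du=0$ and $D^*u=0$ on $U$, where $D^*$ is the formal adjoint of $D$.

\begin{thmB}
For every $k$, every $u\in\cL^k_c(Y)$ and every $v\in\cL^{2n-k-1}(Y)$,
\begin{equation}\label{stokes}
\int_U\{Du,v\}+(-1)^k\int_U\{u,Dv\}=0 .
\end{equation}
If $Y$ is compact, the minimal and the maximal closed extensions of $D$ coincide, and every class in $H^k_{(2)}(U,V)$ contains exactly one harmonic form.
\end{thmB}

Let $H^k_p\subset H^k_{(2)}(U,V)$ be the space of classes of closed forms of level $p$, and put $\epsilon_{k,p}:=i^{-k}(-1)^{p+k(k-1)/2}$.

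\begin{thmC}
Let $Y$ be compact, with a K\"ahler form $\omega$. Then the level components of a harmonic form are harmonic, and
$$H^k_{(2)}(U,V)=\bigoplus_p H^k_p .$$
For $k\leq n$, multiplication by $\omega^{n-k}$ is an isomorphism from $H^k_p$ onto $H^{2n-k}_{p+n-k}$, and the Hermitian form $\epsilon_{k,p}\int_U\{u,v\}\wedge\omega^{n-k}$ is positive definite on the kernel of $\omega^{n-k+1}$ in $H^k_p$.
\end{thmC}

The proof is an induction on the dimension. Mostowski's Lipschitz stratifications reduce Theorems A and B to a problem at one point, around which they are already known. There are two difficulties. The first is that Lipschitz maps do not preserve the K\"ahler identities. We show that the Stokes formula, which they do preserve, implies these identities on the natural domains (Proposition \ref{domain}). The second is that the usual curvature term degenerates in degree $n-1$. We recover the missing positivity from the grading by level (Proposition \ref{identities}(b)), and obtain a weighted Hardy inequality in all degrees below $n$.

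Several of the tools are old. The use of plurisubharmonic weights and of approximation by complete metrics goes back to \cite{de,df}. Together with Hardy inequalities, it is central in \cite{oh1,ps}. The twisted differential below is that of Witten \cite{wi}.

Section 2 contains the geometric and analytic preparation, and Section 3 the induction. In Section 4 we extend the mixed Hodge--Riemann relations of \cite{dn} to $L^2$-cohomology.

\section{Preparatory results}

The first three propositions are geometric. Assume that $n\geq1$, fix $y\in Y$, and shrink $Y$ around $y$ when needed. We begin by choosing coordinates which control the metric $h$.

\begin{prop}\label{tame}
There is a local embedding of $Y$ in $\C^N$, with $y=0$, such that $U_0:=Y\cap\{z_1\cdots z_N\neq0\}$ is dense in $Y$ and contained in $U$, and such that for every tangent vector $\xi$ of $U_0$,
\begin{equation}\label{higgs}
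|\theta(\xi)|\leq C\sum_j\frac{|dz_j(\xi)|}{|z_j|}.
\end{equation}
\end{prop}

\begin{proof}
We use the Schwarz lemma for variations of Hodge structure \cite{gs,si1}: on a disc of radius $R$, the norm of $\theta$ at the centre is at most $C/R$, where $C$ depends only on the rank.

Let $\pi:X\to Y$ be a projective resolution, which is an isomorphism over $U$, such that $\pi^{-1}(Y\setminus U)$ is a simple normal crossing divisor. At each point of $\pi^{-1}(y)$ there are centred coordinates $w_1,\ldots,w_n$ for which this divisor lies in $\{w_1\cdots w_n=0\}$. The Schwarz lemma gives $|\theta|\leq C\sum|dw_i/w_i|$ near that point. The $w_i$ may be taken to be quotients of sections of a relatively ample line bundle. They are then meromorphic on $Y$. Thus $w_i=g_i/g_i'$ with holomorphic germs $g_i,g_i'$ at $y$, which can be chosen to vanish at $y$ and to vanish identically on no component of $Y$. We have $|dw_i/w_i|\leq|dg_i/g_i|+|dg_i'/g_i'|$.

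Finitely many such neighbourhoods cover $\pi^{-1}(y)$. Start from any embedding, with generic linear coordinates. Add as new coordinates all the $g_i,g'_i$, and one function which vanishes on $\{y\}\cup(Y\setminus U)$ but on no component of $Y$.
\end{proof}

Fix this embedding and put $r:=|z|$. Given a stratification, a vector field is called {\it stratified} if at each point where it is defined it is tangent to the stratum of that point. The next statement is Mostowski's theorem.

\begin{prop}\label{mostowski}
A small ball around $0$ in $\C^N$ has a finite stratification by complex manifolds with analytic closures, with the following properties. Let $X_j$ be the union of the strata of dimension at most $j$.
\begin{enumerate}
\item[(a)] $Y$ and the coordinate hyperplanes are unions of strata, and $X_0=\{0\}$.
\item[(b)] There is a constant $C$ such that, whenever $X_{j-1}\subset A\subset X_j$ with $j\geq 1$, every stratified $\lambda$-Lipschitz vector field on $A$ extends to a stratified $C\lambda$-Lipschitz vector field on $X_j$.
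\end{enumerate}
\end{prop}

\begin{proof}
See \cite{mos}, and \cite[Section 1]{pa} for the formulation by vector fields.
\end{proof}

Let $W$ be a stratified Lipschitz vector field on this ball. Its flow $\phi_\tau$ preserves the strata and is bi-Lipschitz with constant $e^{C|\tau|}$. The $j$-th component of $W$ vanishes on $\{z_j=0\}$, so it is $O(|z_j|)$. By \eqref{higgs}, $\theta(W)$ is bounded. Since $D-\theta-\overline\theta$ is a metric connection, it follows that
\begin{equation}\label{transport}
\text{parallel transport along $\phi_\tau$ has norm at most $e^{C|\tau|}$.}
\end{equation}
We shall also use that pull-back by a bi-Lipschitz homeomorphism of manifolds preserves the space of $L^2$ forms with $L^2$ differential, and commutes with the differential \cite{gks}.

In the local statements that follow we assume $U=U_0$ and use the Euclidean metric. For small $\rho\leq 1$ put $B:=Y\cap\{r<\rho\}$ and $B^*:=B\setminus\{0\}$. Let $\cN^\bullet$ be the complex of sections of $\cL^\bullet$ over $B^*$ which vanish near $\{r=\rho\}$. We write $\|\cdot\|$ for the $L^2$-norm, and set
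$$\|u\|_a:=\|r^au\|,\qquad a\in\R .$$

\begin{prop}\label{flows}
{\rm (a)} Let $x\in B^*$ lie on a stratum of dimension $d\geq1$. There is an affine subspace $\Sigma\ni x$ such that, near $x$, the space $Y':=Y\cap\Sigma$ has pure dimension $n-d$, and $U':=U\cap\Sigma$ is smooth and dense in $Y'$. Moreover, there is a germ of bi-Lipschitz homeomorphism
$$\Phi:\big(Y'\times\R^{2d},(x,0)\big)\longrightarrow(Y,x)$$
which preserves the strata and sends $U'\times\R^{2d}$ onto $U$. The flat bundles $\Phi^*V$ and $\pr^*(V|_{U'})$ are isomorphic, with equivalent metrics and the same flat Hermitian form.

{\rm (b)} There is a linear map $K:\cN^k\to\cN^{k-1}$ such that $DK+KD=\operatorname{id}$, and $\|Ku\|_b\leq C\|u\|_b$ for all sufficiently large $b$.
\end{prop}

\begin{proof}
(a) Choose an affine map $\tau:\C^N\to\C^d=\R^{2d}$ which vanishes at $x$ and gives local coordinates on the stratum, and let $\Sigma:=\tau^{-1}(0)$. By Proposition \ref{mostowski}(b), any real basis of the tangent space of the stratum at $x$ extends to stratified Lipschitz fields on the ball. Suitable combinations of these, with Lipschitz coefficients, are stratified fields $W_1,\ldots,W_{2d}$ near $x$ with $d\tau_i(W_j)=\delta_{ij}$. In particular $\Sigma$ is transverse to the nearby strata. If $\phi^j$ is the flow of $W_j$, put
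$$\Phi(z,\tau):=\phi^1_{\tau_1}\circ\cdots\circ\phi^{2d}_{\tau_{2d}}(z).$$
This map is Lipschitz and preserves the strata. So does its inverse, which is obtained by running the flows backwards. This gives the assertions on $Y'$ and $U'$. The two flat bundles are identified by parallel transport along the flows, and \eqref{transport} compares their metrics.

(b) We first construct, by induction on $j$, a stratified Lipschitz field $W$ on $X_j$ with $\operatorname{Re}\la W(z),z\ra\geq c|z|^2$ near $0$, for some $c>0$. Suppose it is given on $X_{j-1}$, and extend it to $X_j$. Let $\sigma(z)$ be the distance from $z$ to $X_{j-1}$. For small $\eta>0$ the inequality persists, with $c/2$, on $\{\sigma\leq2\eta|z|\}$.

For $z\in X_j\setminus X_{j-1}$ let $\Pi_z$ be the orthogonal projection onto the tangent space of the stratum. Apply Proposition \ref{mostowski}(b) to a field which is zero on $X_{j-1}$ and is a unit tangent vector at $z$. This yields
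$$\|\Pi_z-\Pi_{z'}\|\leq C|z-z'|/\sigma(z),\qquad z'\in X_j\setminus X_{j-1}.$$
Hence $W'(z):=\Pi_zz$ is Lipschitz on $\{\sigma\geq\eta|z|\}$. Near $0$ we have $\la W'(z),z\ra\geq|z|^2/2$, by Whitney's lemma on limits of secants \cite{wh}. Let $\chi$ be a smooth function with values in $[0,1]$, equal to $0$ on $[0,\eta]$ and to $1$ on $[2\eta,\infty)$. Since $W$ and $W'$ are $O(|z|)$, the field $W+\chi(\sigma/|z|)(W'-W)$ is Lipschitz. It has the required property on $X_j$.

At the end we divide $W$ by $\operatorname{Re}\la W,z\ra/|z|^2$. The field remains Lipschitz, and its flow now satisfies $r\circ\phi_\tau=e^\tau r$. For $u\in\cN^k$ define
$$Ku: =-\int_0^\infty\phi_\tau^*(\iota_Wu)\,d\tau .$$
Here $u$ is extended by zero outside $B$, and the fibres of $V$ are identified by parallel transport. Locally on $B^*$ the integral is over a bounded interval. The identity $DK+KD=\operatorname{id}$ is Cartan's homotopy formula. It holds for smooth $u$, and in general by regularization on $U$. By \eqref{transport} we have $\|\phi_\tau^*w\|_b\leq e^{(C-b)\tau}\|w\|_b$, which gives the estimate for $b>C$.
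\end{proof}

We turn to the analysis. We say that {\it the Stokes formula holds on} an open set $O\subset Y$ if \eqref{stokes} holds with $Y$ replaced by $O$. By partitions of unity this is a local property. By means of the Hodge star operator it can be written
\begin{equation}\label{adjoint}
\la Du,w\ra=\la u,D^*w\ra ,
\end{equation}
for all $u\in\cL^\bullet_c(O)$ and all $w$ such that $w$ and $D^*w$ are square integrable near every point of $O$.

In the next two propositions $O$ carries a K\"ahler form $\omega$. Let $L$ be multiplication by $\omega$, and $\Lambda$ its adjoint. Let $u_p$ denote the component of level $p$ of $u$. Write $D=D'+D''$, where $D':=\partial+\overline\theta$ raises the level by one and $D'':=\overline\partial+\theta$ preserves it. Put $D^c:=i(D''-D')$, and on scalar forms $d^c:=i(\overline\partial-\partial)$. Deligne's K\"ahler identities \cite{zu,si2} are the following identities of differential operators on $U$:
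\begin{equation}\label{kahler}
[\Lambda,D'']=-iD'^*,\qquad[\Lambda,D']=iD''^* .
\end{equation}
They imply that $\Delta:=DD^*+D^*D$ commutes formally with $L$, with $\Lambda$ and with the maps $u\mapsto u_p$. Let $\cD(O)$ be the space of forms $u$ with compact support in $O$ such that $u,Du,D^*u\in L^2$. Set
$$E(u,w):=\la Du,Dw\ra+\la D^*u,D^*w\ra .$$
Forms with compact support in $U$ need not be dense in $\cD(O)$. The following result replaces such a density statement.

\begin{prop}\label{domain}
Assume that the Stokes formula holds on $O$. Let $T$ be $L$, $\Lambda$, or one of the maps $u\mapsto u_p$. Then $T$ preserves $\cD(O)$, and $E(Tu,w)=E(u,T^*w)$ for $u,w\in\cD(O)$.
\end{prop}

\begin{proof}
Split $u$ by a partition of unity, and multiply $w$ by a cut-off equal to $1$ near the support of each piece. We may then assume that both forms are supported in $\{r<\rho/2\}$, where $B=Y\cap\{r<\rho\}\Subset O$ is a small ball in a local embedding. Add to $\omega$ the form $dd^c\chi(r^2)$. Here $\chi(t)$ is convex and increasing, vanishes for $t\leq\rho^2/4$, and differs from $-\log(\rho^2-t)$ by a constant near $\rho^2$. This changes nothing near the supports.

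For the new metric, still denoted by $\omega$, the space $B$ has an exhaustion function with bounded gradient. Using cut-offs we see that \eqref{adjoint} holds as soon as $u,Du,w,D^*w\in L^2(B)$. So the maximal extensions of $D$ and $D^*$ are adjoint to each other. Consequently $\Delta$ is self-adjoint and non-negative on the domain
\begin{equation}\label{dom}
\{u:\ u,\ Du,\ D^*u,\ D^*Du,\ DD^*u\in L^2(B)\},
\end{equation}
and the domain of $\Delta^{1/2}$ is $\{u:\ u,Du,D^*u\in L^2(B)\}$. It is therefore enough to show that $T$ commutes with $R:=(1+\Delta)^{-1}$.

Write $B\setminus U=\{g_1=\cdots=g_m=0\}$, with $g_j$ holomorphic and $\psi:=\log\sum|g_j|^2<-1$. For $\varepsilon>0$ put
$$\omega_\varepsilon:=\omega+\varepsilon\,dd^c\big(-\log(-\psi)\big)\geq\omega+\varepsilon\,\psi^{-2}d\psi\wedge d^c\psi .$$
These are complete K\"ahler metrics on $B\cap U$, and they converge to $\omega$ in $\mathcal C^\infty_{\rm loc}(B\cap U)$. The corresponding Laplacians $\Delta_\varepsilon$ are essentially self-adjoint on test forms \cite{che}. Hence $R_\varepsilon:=(1+\Delta_\varepsilon)^{-1}$ commutes with the operator $T_\varepsilon$ defined by $\omega_\varepsilon$.

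Let $\varphi_\varepsilon\to\varphi$ be test forms on $B\cap U$, with supports in a fixed compact set, and let $u_\varepsilon:=R_\varepsilon\varphi_\varepsilon$. Computing with $\omega_\varepsilon$, we have
$$\|\varphi_\varepsilon\|^2=\|u_\varepsilon\|^2+2\|Du_\varepsilon\|^2+2\|D^*u_\varepsilon\|^2+\|D^*Du_\varepsilon\|^2+\|DD^*u_\varepsilon\|^2 .$$
Let $u$ be a weak limit of a subsequence of $u_\varepsilon$ in $L^2_{\rm loc}(B\cap U)$. By lower semicontinuity $u$ belongs to \eqref{dom}, and $(1+\Delta)u=\varphi$. Thus $u=R\varphi$, and $R_\varepsilon\varphi_\varepsilon$ converges weakly to $R\varphi$ on compact subsets of $B\cap U$. Passing to the limit in $R_\varepsilon T_\varepsilon\varphi=T_\varepsilon R_\varepsilon\varphi$ gives $RT\varphi=TR\varphi$. Test forms are dense in $L^2$, so $RT=TR$.
\end{proof}

It follows that $D'$, $D''$ and their adjoints map $\cD(O)$ into $L^2$. Let $f$ be a real function on $O$ which is locally the restriction of a smooth function on $\C^N$. Denote by $e$ and $\overline e$ exterior multiplication by $\partial f$ and by $\overline\partial f$. Define
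$$D'_f:=D'+\overline e,\qquad D''_f:=D''+e ,$$
$$D_f:=D'_f+D''_f=D+df\wedge\,,\qquad D_f^c:=i(D''_f-D'_f)=D^c-d^cf\wedge\, .$$
Taking commutators of \eqref{kahler} with $f$, we see that $D'_f$ and $D''_f$ satisfy \eqref{kahler} too. For $u\in\cD(O)$ put
$$E_f(u):=\|D_fu\|^2+\|D_f^*u\|^2,\qquad E^c_f(u):=\|D^c_fu\|^2+\|D_f^{c*}u\|^2,$$
and $q_f(u):=\la[df\wedge d^cf,\Lambda]u,u\ra$. A computation in a unitary frame whose first covector is proportional to $\partial f$ gives
\begin{equation}\label{qf}
q_f(u)=2\|e^*u\|^2+2\|\overline e^*u\|^2-\big\||df|\,u\big\|^2 .
\end{equation}
Part (a) below is a form of the Bochner--Kodaira--Nakano identity.

\begin{prop}\label{identities}
Assume that the Stokes formula holds on $O$, and let $u\in\cD(O)$. Put $\cE:=E_f(u)+E^c_f(u)$. Then
\begin{enumerate}
\item[(a)] $E_f(u)=E_f^c(u)+2\la[dd^cf,\Lambda]u,u\ra$;
\item[(b)] $|q_f(u)|\leq C\big(\cE^{1/2}\big\||df|\,u\big\|+\cE\big)$,
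\end{enumerate}
where $C$ depends only on $n$ and on the indices $\ell$ with $V^\ell\neq0$.
\end{prop}

\begin{proof}
Let $u,w\in\cD(O)$. By \eqref{adjoint} we have $\la Du,D^*w\ra=0$. By Proposition \ref{domain} we may apply this to the level components of $u$ and $w$. Comparing levels, we get
\begin{equation}\label{orth}
\la D'u,D'^*w\ra=\la D''u,D''^*w\ra=\la D'u,D''^*w\ra+\la D''u,D'^*w\ra=0 .
\end{equation}
The adjunction formula \eqref{adjoint} also holds for $D^c$ when $w\in\cD(O)$. Indeed $D^c=J^{-1}DJ$, where $J$ multiplies $k$-forms of level $p$ by $i^{2p-k}$, and $J$ preserves $\cD(O)$.

Let $(A_1,A_2)$ be one of the pairs $(D_f,D^c_f)$ and $(D'',-iD')$. In both cases $[\Lambda,A_2]=A_1^*$ and $[\Lambda,A_1]=-A_2^*$. Taking adjoints gives $LA_1^*=A_1^*L+A_2$ and $A_1=A_2^*L-LA_2^*$. Therefore, with no integration by parts,
\begin{align*}
\|A_1^*u\|^2&=\|A_2u\|^2+\la A_2u,A_1^*Lu\ra-\la A_2\Lambda u,A_1^*u\ra,\\
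\|A_1u\|^2&=\|A_2^*u\|^2+\la A_1u,A_2^*Lu\ra-\la A_1\Lambda u,A_2^*u\ra .
\end{align*}
All the terms are defined, since $Lu,\Lambda u\in\cD(O)$. Put
$$\Gamma(u,w):=\la A_2u,A_1^*w\ra+\la A_1u,A_2^*w\ra .$$
Adding the two identities, we obtain
\begin{equation}\label{bkn}
\|A_1u\|^2+\|A_1^*u\|^2=\|A_2u\|^2+\|A_2^*u\|^2+\Gamma(u,Lu)-\Gamma(\Lambda u,u).
\end{equation}

Consider the first pair. In $\Gamma(u,w)$, the terms not containing $f$ add up to zero by \eqref{orth}, and the terms quadratic in $f$ cancel. The remaining terms are
$$\la df\wedge D^cu,w\ra+\la df\wedge u,D^{c*}w\ra-\la d^cf\wedge Du,w\ra-\la d^cf\wedge u,D^*w\ra .$$
By adjunction their sum is $-2\la dd^cf\wedge u,w\ra$. So \eqref{bkn} gives (a).

For the second pair $\Gamma=0$, by \eqref{orth}. Thus for every $p$,
\begin{equation}\label{balance}
\|D'u_p\|^2+\|D'^*u_p\|^2-\|D''u_p\|^2-\|D''^*u_p\|^2=0 .
\end{equation}
The operator $e$ raises the level by one, and $\overline e$ preserves it. Hence
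\begin{align*}
D'u_p&=-\overline e\,u_{p+1}+(D'_fu)_{p+1},& D'^*u_p&=-\overline e^*u_{p-1}+(D_f'^*u)_{p-1},\\
D''u_p&=-e\,u_{p-1}+(D''_fu)_{p},& D''^*u_p&=-e^*u_{p+1}+(D_f''^*u)_{p}.
\end{align*}
By the parallelogram law, the last term of each of these formulas has norm at most $\cE^{1/2}$. Substitute them in \eqref{balance}, multiply by $p$, and sum over $p$. We find that
$$\sum_pp\Big(\|\overline e\,u_{p+1}\|^2-\|e^*u_{p+1}\|^2+\|\overline e^*u_{p-1}\|^2-\|e\,u_{p-1}\|^2\Big)$$
is bounded in modulus by the right-hand side of (b). Now $ee^*+e^*e=\overline e\,\overline e^*+\overline e^*\overline e=|df|^2/2$. So \eqref{qf} gives
$$\|\overline e^*u_p\|^2-\|e\,u_p\|^2=\tfrac12q_f(u_p)=-\big(\|\overline e\,u_p\|^2-\|e^*u_p\|^2\big).$$
The sum above is therefore $\frac12\sum_p\big((p+1)-(p-1)\big)q_f(u_p)=q_f(u)$.
\end{proof}

We come back to the ball $B$, with $\omega=\frac14dd^cr^2$. The formal adjoint of $D$ for the norm $\|\cdot\|_a$ is $\delta_au:=r^{-2a}D^*(r^{2a}u)$. The following Hardy inequality is our main estimate. No decay at the origin is assumed beyond the finiteness of the norms in the hypothesis.

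\begin{prop}\label{hardy}
Assume that the Stokes formula holds on $B^*$. Let $k\leq n-1$ and $a>0$. If $u\in\cN^k$ and $\|u\|_a$, $\|Du\|_a$, $\|\delta_au\|_a$ are finite, then
$$\|u\|_{a-1}\leq C\big(1+a^{-1}\big)\big(\|Du\|_a+\|\delta_au\|_a\big),$$
where $C$ is independent of $a$ and $u$.
\end{prop}

\begin{proof}
Assume first that $u\in\cD(B^*)$. Let $s>0$, $f:=-s\log r$ and $v:=r^su$. Let $\iota$ be the adjoint of exterior multiplication by $d\log r$. Then
\begin{equation}\label{gauge}
D_fv=r^sDu,\qquad D_f^*v=r^s\delta_au+2(a-s)\,\iota v .
\end{equation}
We have $2dd^cf=-4s\,r^{-2}\omega+4s^{-1}df\wedge d^cf$, and $[\omega,\Lambda]=k-n$ on $k$-forms. So Proposition \ref{identities}(a) reads
\begin{equation}\label{main}
E_f(v)=E_f^c(v)+4s(n-k)\|v/r\|^2+4s^{-1}q_f(v).
\end{equation}
Since $|dr|\leq1$ and $e^*+\overline e^*=-s\iota$, formula \eqref{qf} gives $q_f(v)\geq s^2\big(\|\iota v\|^2-\|v/r\|^2\big)$. As $n-k\geq1$, we deduce that
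\begin{equation}\label{radial}
E_f(v)\geq E^c_f(v)+4s\|\iota v\|^2 .
\end{equation}
In particular $E_f^c(v)\leq E_f(v)$. Now \eqref{main} and Proposition \ref{identities}(b) give
$$4s\|v/r\|^2\leq E_f(v)+C\Big(E_f(v)^{1/2}\|v/r\|+s^{-1}E_f(v)\Big).$$
It follows that
\begin{equation}\label{coercive}
\|u\|_{s-1}=\|v/r\|\leq C\big(1+s^{-1}\big)E_f(v)^{1/2}.
\end{equation}
Let $a\leq s\leq a+1$. By \eqref{gauge} and \eqref{radial},
$$E_f(v)^{1/2}\leq\|Du\|_s+\|\delta_au\|_s+\frac{s-a}{\sqrt s}\,E_f(v)^{1/2},$$
and $(s-a)/\sqrt s\leq(a+1)^{-1/2}<1$. Together with \eqref{coercive}, this yields
\begin{equation}\label{family}
\|u\|_{s-1}\leq C_a\big(\|Du\|_s+\|\delta_au\|_s\big),\qquad a\leq s\leq a+1,
\end{equation}
with $C_a$ independent of $s$. For $s=a$ the constant can be taken to be $C(1+a^{-1})$.

The inequality \eqref{family} extends, with the same constants, to every $u\in\cN^k$ for which its three norms are finite. Indeed, we can multiply $u$ by a cut-off which is $0$ for $r<t$ and $1$ for $r>2t$, with gradient $O(1/r)$, and let $t\to0$.

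Now let $u$ be as in the statement. It remains to show that $\|u\|_{a-1}<\infty$. We know that $\|u\|_{s-1}<\infty$ for $s=a+1$. Suppose this holds for some $s\in(a,a+1]$, and put $\eta:=\min\{s-a,1/(4C_a)\}$. The function $\kappa:=\max(r,t)^{-\eta}$ is bounded, and $|d\kappa|\leq\eta\kappa/r$. Applying \eqref{family} to $\kappa u$, we get
$$\|\kappa u\|_{s-1}\leq C_a\big(\|Du\|_{s-\eta}+\|\delta_au\|_{s-\eta}\big)+2C_a\eta\,\|\kappa u\|_{s-1}.$$
The last term can be absorbed. The other two are finite, because $r\leq1$ and $s-\eta\geq a$. Letting $t\to0$, we obtain $\|u\|_{s-\eta-1}<\infty$. After finitely many steps we reach $s=a$.
\end{proof}

\section{Proof of the main results}

We recall the properties of $\IC(V)$ that we need (see \cite{gm,bo}). It is characterized, up to a unique isomorphism which is the identity on $U$, by conditions that are local on $Y$. It does not change when $U$ is shrunk, and it is invariant under stratum-preserving homeomorphisms. On $Y'\times\R^m$ it is the inverse image of the intersection complex of $Y'$. Its cohomology on $B^*$, with or without compact supports, is finite dimensional. Finally, if $j:B^*\to B$ is the inclusion, then on $B$
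\begin{equation}\label{deligne}
\IC(V)=\tau_{\leq n-1}Rj_*j^*\IC(V).
\end{equation}

\smallskip

\noindent{\bf Proof of Theorems A and B.}
We prove the Stokes formula and the isomorphism $\cL^\bullet\simeq\IC(V)$ together, for all $(Y,U,V)$, by induction on $n$. The case $n=0$ is trivial. Both statements are local and independent of the metric. So we work near a point $y=0$, in the embedding of Proposition \ref{tame}.

We may replace $U$ by $U_0$. Indeed, suppose that the Stokes formula is proved for $U_0$. Applied with a test form on $U$, it shows that the derivative on $U_0$ of a section of the complex defined by $U_0$ is also its derivative on $U$. Hence $U$ and $U_0$ define the same complex $\cL^\bullet$.

\smallskip

{\it Step 1. Both statements hold on $B^*$.}
Every point of $B^*$ lies on a stratum of positive dimension. By Proposition \ref{flows}(a), it suffices to consider $Y'\times\R^m$ with the product metric and with coefficients $\pr^*(V|_{U'})$. Here $\dim Y'<n$, so both statements hold on $Y'$.

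To check \eqref{stokes} we may assume that $u$ and $v$ have compact supports. After convolution in the variable $\tau\in\R^m$, the coefficients of the monomials $d\tau_I$ in $u$ and $v$ are smooth functions of $\tau$ with values in $\cL^\bullet_c(Y')$. The part of \eqref{stokes} containing derivatives along $Y'$ vanishes for each $\tau$. The other part is the integral over $\R^m$ of an exact form with compact support. Hence \eqref{stokes} holds.

For the second statement, consider the homotopy operator of the Poincar\'e lemma in one variable $\tau_i$, averaged over the base point. It is bounded in $L^2$ on bounded intervals. Using it for each variable, we see that the natural map $\pr^{-1}\cL^\bullet_{Y'}\to\cL^\bullet_{Y'\times\R^m}$ is a quasi-isomorphism. The first of these complexes is $\pr^{-1}\IC(V|_{U'})$, as required.

\smallskip

Put $B':=Y\cap\{r<\rho/2\}$. Fix a smooth function $\chi$ with compact support in $B$ and equal to $1$ on $B'$.

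\smallskip

{\it Step 2. Let $k\leq n-1$ and $a>0$. Let $u\in\cN^k$ with $\|u\|_a+\|Du\|_a<\infty$. Then there is $u_a\in\cN^k$ with $Du_a=Du$ and}
\begin{equation}\label{gain}
\|r^{a-1}u_a\|_{L^2(B')}\leq C\big(1+a^{-1}\big)\big(\|u\|_a+\|Du\|_a\big).
\end{equation}
In the Hilbert space defined by $\|\cdot\|_a$ on $B$, let $u'$ be the projection of $u$ onto the orthogonal complement of $D\mathcal C^\infty_c(B\cap U)$. Then $Du'=Du$, $\delta_au'=0$ and $\|u'\|_a\leq\|u\|_a$. By Step 1, Proposition \ref{hardy} applies to $\chi u'$. It shows that $u'$ satisfies \eqref{gain}.

The form $u-u'$ is a limit of exact forms in the Fr\'echet space $\cL^k(B^*)$. By Step 1 the complex $\cL^\bullet(B^*)$ has finite dimensional cohomology, so the exact forms are a closed subspace. Hence $u-u'=D\gamma$ with $\gamma\in\cL^{k-1}(B^*)$. We take $u_a:=u-D(\chi\gamma)$, which equals $u'$ on $B'$.

\smallskip

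{\it Step 3. The complex $\cL_c^\bullet(B)$ has no cohomology in degrees $k\leq n$.}
Let $\varphi\in\cL^k_c(B)$ be closed. By Proposition \ref{flows}(b), on $B^*$ we have $\varphi=Du$, with $u=K\varphi\in\cN^{k-1}$ and $\|u\|_b<\infty$ for some integer $b\geq1$. Also $\|\varphi\|_a<\infty$ for all $a\geq0$. Apply Step 2 successively with $a=b,b-1,\ldots,1$. We obtain a primitive of $\varphi$ in $\cN^{k-1}$ which is square integrable, that is, a primitive in $\cL^{k-1}_c(B)$.

\smallskip

{\it Step 4. The Stokes formula holds on $B$.}
Denote the left-hand side of \eqref{stokes} by $I(u,v)$. We may assume that both forms have compact support in $B$. Their degrees add up to $2n-1$, so by symmetry we may assume that $u$ has degree $k\leq n-1$. We argue by induction on $k$, the case $k<0$ being empty.

For $0<a<1$ let $u_a$ be given by Step 2. Then $u_a\in\cL^k_c(B)$, and
\begin{equation}\label{uniform}
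\|r^{a-1}u_a\|_{L^2(B')}\leq C/a
\end{equation}
with $C$ independent of $a$. The form $u-u_a$ is closed. By Step 3 it equals $D\beta$ for some $\beta\in\cL^{k-1}_c(B)$. By the induction hypothesis,
$$I(u,v)-I(u_a,v)=I(D\beta,v)=(-1)^kI(\beta,Dv)=0 .$$

Let $\chi_a$ be equal to $1$ for $r\leq e^{-2/a}$, equal to $0$ for $r\geq e^{-1/a}$, and affine in $\log r$ in between. The form $(1-\chi_a)u_a$ has compact support in $B^*$. So Step 1 gives $I(u,v)=I(\chi_au_a,v)$. We have
$$|d\chi_a|\leq e^2a\,r^{a-1},\qquad\chi_a\leq e^{-(1-a)/a}\,r^{a-1}.$$
By \eqref{uniform}, the forms $\chi_au_a$ and $D(\chi_au_a)=\chi_aDu+d\chi_a\wedge u_a$ remain bounded in $L^2$ as $a\to0$. Their supports shrink to the origin, and $v,Dv\in L^2$. By the Cauchy--Schwarz inequality, $I(\chi_au_a,v)\to0$. Hence $I(u,v)=0$.

\smallskip

{\it Step 5. The stalk $\cL^\bullet_y$ has no cohomology in degrees $k\geq n$.}
Put $m:=2n-k\leq n$. We first assume that $H^{m+1}(\cL^\bullet_c(B))$ is finite dimensional for all small $B$.

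Let $Z$ be the Hilbert space of closed $L^2$ forms of degree $m+1$ supported in $\overline{B'}$. For a compact set $F\subset B$, let $Z_F\subset Z$ consist of the forms which have a primitive in $\cL^m_c(B)$ supported in $F$. This space is the image of a Hilbert space under a continuous linear map. The union of the $Z_F$ along an exhaustion of $B$ has a finite dimensional complement $G$ in $Z$. By Baire's theorem and the open mapping theorem, $Z=Z_F\oplus G$ for some $F$, and the primitives can be chosen with a uniform bound. So for every test form $\varphi$ of degree $m$ on $B'\cap U$, there is $\varphi'\in\cL^m_c(B)$, supported in $F$, with
$$D\varphi'=D\varphi,\qquad\|\varphi'\|\leq C\|D\varphi\| .$$

Let $\psi\in\cL^k(B)$ be closed. By Step 3, $\varphi-\varphi'$ is exact in $\cL^\bullet_c(B)$. So Step 4 gives
$$\Big|\int\{\psi,\varphi\}\Big|=\Big|\int\{\psi,\varphi'\}\Big|\leq C\|D\varphi\| .$$
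By the Riesz representation theorem, $\psi=Du$ on $B'\cap U$ for some $u\in L^2(B')$. Since $\rho$ is arbitrarily small, $H^k(\cL^\bullet_y)=0$.

It remains to verify the assumption. For $k\geq n+1$ it follows from Step 3. In particular $H^{n+1}(\cL^\bullet_y)=0$. Since the sheaves are fine, we have an exact sequence
$$H^{n+1}(\cL^\bullet_c(B^*))\longrightarrow H^{n+1}(\cL^\bullet_c(B))\longrightarrow H^{n+1}(\cL^\bullet_y)=0 .$$
The first space is finite dimensional by Step 1. So the assumption also holds for $k=n$.

\smallskip

{\it Step 6. Conclusion.}
The sheaves being fine, $Rj_*j^*\cL^\bullet=j_*j^*\cL^\bullet$, and the sections of this complex with compact support in $B$ form $\cN^\bullet$. The cone of the natural map $\cL^\bullet\to j_*j^*\cL^\bullet$ is supported at $y$. Its cohomology is therefore that of the cone of $\cL^\bullet_c(B)\to\cN^\bullet$. But $\cN^\bullet$ is acyclic by Proposition \ref{flows}(b). So Step 3 shows that the natural map induces isomorphisms on the cohomology of the stalks at $y$ in degrees $\leq n-1$. Together with Steps 1 and 5 and with \eqref{deligne}, this gives
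$$\cL^\bullet\simeq\tau_{\leq n-1}Rj_*j^*\cL^\bullet\simeq\IC(V)$$
on $B$. The induction is complete. Taking global sections of the fine complex $\cL^\bullet$ finishes the proof of Theorem A.

Finally, let $Y$ be compact. By \eqref{adjoint}, the maximal extension of $D$ is contained in the adjoint of the maximal extension of $D^*$. This adjoint is the minimal extension of $D$, so the two extensions of $D$ coincide. By Theorem A the cohomology is finite dimensional, so $D$ has closed range. The harmonic forms are the closed forms orthogonal to this range, and each class contains exactly one of them. \hfill$\square$

\smallskip

\noindent{\bf Proof of Theorem C.}
By Theorem B, Proposition \ref{domain} applies with $O=Y$. The self-adjoint operator $\Delta$ associated with the closed form $E$ on $\cD(Y)$ thus commutes with $L$, with $\Lambda$ and with the level projections. So do the harmonic projection and the Green operator. Hence $H^k_p$ is identified with the space of harmonic $k$-forms of level $p$, which gives the decomposition.

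Pointwise, $L^{n-k}$ is bijective on $k$-forms, and its inverse is a polynomial in $L$ and $\Lambda$. It is therefore bijective on harmonic forms. If $u$ is harmonic and $L^{n-k+1}u$ is exact, then $L^{n-k+1}u=0$, because this form is harmonic. The positivity now follows by integrating the pointwise Hodge--Riemann relations. Indeed, on forms of bidegree $(i,j)$ with values in $V^\ell$, where $i+j=k$ and $i+\ell=p$, the factor $(-1)^\ell\epsilon_{k,p}$ is the classical constant $\sqrt{-1}^{\,i-j}(-1)^{k(k-1)/2}$. \hfill$\square$

\section{A mixed version of the Hodge--Riemann theorem}

Let $Y$ be compact, let $0\leq k\leq n$, and let $\omega_1,\ldots,\omega_{n-k+1}$ be arbitrary K\"ahler forms on $Y$. They are equivalent as metrics, so they define the same spaces $H^k_p$ and all act on $L^2$-cohomology. Put
$$\Omega:=\omega_1\wedge\cdots\wedge\omega_{n-k},\qquad\Omega':=\Omega\wedge\omega_{n-k+1},$$
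and
$$Q(u,v):=\epsilon_{k,p}\int_U\{u,v\}\wedge\Omega .$$
By Theorem B, $Q$ is well defined on $H^k_p$. Let $P^k_p\subset H^k_p$ be the kernel of multiplication by $\Omega'$.

\begin{theorem}\label{mixed}
The form $Q$ is positive definite on $P^k_p$. Multiplication by $\Omega$ is an isomorphism from $H^k_p$ onto $H^{2n-k}_{p+n-k}$, and
$$H^k_p=P^k_p\oplus\omega_{n-k+1}\wedge H^{k-2}_{p-1}.$$
\end{theorem}

\begin{proof}
As in \cite{dn}, we correct a closed form by an exact one so as to make it primitive at every point. We solve the resulting equation by the continuity method.

Timorin's theorem \cite{ti} says that the integrand of $Q(u,u)$ is positive at each point where $u\neq0$ and $u\wedge\Omega'=0$. It applies to $V$-valued forms of level $p$ because the $V^\ell$ are mutually orthogonal. As in \cite[Proposition 2.2]{dn}, it follows that
\begin{equation}\label{pointwise}
\|u\|^2\leq C\big(\|u\wedge\Omega'\|^2+Q(u,u)\big)+C_1\|u\wedge\Omega'\|^2
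\end{equation}
for all $L^2$ forms of degree $k$ and level $p$. By compactness, the constants depend only on upper and lower bounds for the $\omega_j$ in terms of a fixed K\"ahler form $\omega$.

Let $\mathcal B^k_p$ be the Hilbert space of forms of level $p$ in $D\cL^{k-1}(Y)$. By Theorem B, $Q(b,b)=0$ for $b\in\mathcal B^k_p$. So \eqref{pointwise} shows that the map
$$\mathcal B^k_p\longrightarrow\mathcal B^{2n-k+2}_{p+n-k+1},\qquad b\longmapsto b\wedge\Omega',$$
is bounded from below. We claim that it is onto. Replace each $\omega_j$ by $(1-t)\omega+t\omega_j$, for $0\leq t\leq1$. This gives a norm-continuous family of maps with a uniform lower bound. It is therefore enough to treat $t=0$, where the map is $L^{n-k+1}$.

Let $\gamma$ belong to the target, and let $g$ be its image under the Green operator. Then $g$ is closed and of pure level, so $D^cg=0$. Since $D^*=[\Lambda,D^c]$, we get
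$$\gamma=DD^*g=-DD^c\Lambda g .$$
The form $g$ has degree $2n-k+2$. So $g=L^{n-k+2}g'$, where $g'$ is obtained from $g$ by a polynomial in $L$ and $\Lambda$. Commuting $\Lambda$ with the powers of $L$, we can write $\Lambda g=L^{n-k+1}w$, where $w$ has degree $k-2$ and level $p-1$ and lies in the domain of $\Delta$. Then $w$ and $Dw$ belong to $\cD(Y)$, so $D^cw$ and $DD^cw=-D^cDw$ are in $L^2$. Since $DD^c=2iD'D''$, the form $b:=-DD^cw$ belongs to $\mathcal B^k_p$. It satisfies $L^{n-k+1}b=\gamma$, which proves the claim.

Now let $u$ be a closed form of level $p$ whose class is in $P^k_p$. By the claim, $(u-b)\wedge\Omega'=0$ for some $b\in\mathcal B^k_p$. Theorem B and Timorin's theorem give
$$Q(u,u)=Q(u-b,u-b)\geq0,$$
with equality only if $u=b$, that is, only if the class of $u$ is zero.

A class killed by $\Omega$ lies in $P^k_p$ and is isotropic for $Q$, so it is zero. The spaces $H^k_p$ and $H^{2n-k}_{p+n-k}$ have the same dimension by Theorem C, and the second assertion follows. Applied in degree $k-2$, it shows that $\Omega'\wedge\omega_{n-k+1}$ maps $H^{k-2}_{p-1}$ isomorphically onto $H^{2n-k+2}_{p+n-k+1}$. This gives the decomposition.
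\end{proof}

\begin{rems}
For $Y$ smooth and $V=\C$, Theorem \ref{mixed} is the theorem of Dinh and Nguy\^en. For polarized Hodge--Lefschetz modules, mixed relations were obtained algebraically by Cattani \cite{ca}. What is new here is that they hold for the $L^2$ forms of the given singular metrics.

Suppose that the $\omega_j$ are restrictions of smooth closed forms in local embeddings. On a resolution $X$ of $Y$ they then define nef classes, for which the hard Lefschetz theorem on $H^\bullet(X)$ fails in general (see \cite{dcm,hu}). Theorem \ref{mixed} shows that it survives on the $L^2$-cohomology of the degenerate metrics.

We have not compared the Hodge structure of Theorem C with the one that Saito \cite{sa} constructs on intersection cohomology.
\end{rems}

\end{document}
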